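# Universal total anomalous dissipation at the Osgood threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every concave non-Osgood modulus of continuity $\omega$ and every $d\ge2$, we construct one divergence-free field in $C([0,1];C^\omega(\mathbb T^d))$ that dissipates the entire variance of every $L^2$ datum in the vanishing diffusivity limit. The convergence holds in operator norm. For $d\ge3$ we also construct an autonomous $C^\omega$ field for which all solutions decay exponentially, with constants independent of the diffusivity.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. For a bounded divergence-free field $u$, let $S^\kappa_{s,t}$ be the propagator of
$$\partial_tf^\kappa+u\cdot\nabla f^\kappa=\kappa\Delta f^\kappa .\tag{1.1}$$
We write $\Pi f=\int f$, and $\|\cdot\|$ for the $L^2$ norm or the $L^2$ operator norm. A datum $f_0$ exhibits *anomalous dissipation* if $\liminf_{\kappa\to0}\kappa\int_0^T\|\nabla f^\kappa\|^2\,dt>0$.

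A *modulus* is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes exactly at $0$. It is *non-Osgood* if $\int_0^1dr/\omega(r)<\infty$. If this integral diverges, no field in $L^\infty_tC^\omega_x$ produces anomalous dissipation; see [LLT, §1].

### Previous results

The first deterministic example of anomalous dissipation is due to Drivas, Elgindi, Iyer and Jeong [DEIJ]. The results closest to ours are the following.

* **Elgindi and Liss** [EL, Theorem 1] constructed a field on $\mathbb T^2$ that lies in $C^\infty_tC^\alpha_x$ for all $\alpha<1$ and has modulus $r(1+|\log r|^4)$. Every nonconstant smooth datum loses a positive, datum-dependent fraction of its variance. The exponent $4$ can be replaced by any $p>3$. They asked whether the Osgood threshold can be reached [EL, §3.1], and whether an autonomous three-dimensional flow can give anomalous dissipation for all smooth data [EL, §3.2].
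* **Hess-Childs and Rowan** [HR1], see also [HR2], constructed for each $\alpha<1$ a field in $L^\infty_tC^\alpha_x$ with $\|S^\kappa_{0,1}-\Pi\|\to0$ at an algebraic rate. They remark that a refinement would cover all $\alpha<1$ at once.
* **Liss, Luan and Tan** [LLT] reached every non-Osgood modulus, following the non-uniqueness theorem of Colombo and Kumar [CK]. They obtain positive dissipation for a datum $\cos(mx)$. Their field depends on the datum, and they leave data-independent constructions aside.
* **Johansson and Sorella** [JS1, JS2] constructed autonomous Hölder fields with anomalous dissipation for particular data.

### New results

**Theorem 1.** *Let $d\ge2$ and let $\omega$ be a non-Osgood modulus. There is a divergence-free field*
$$u\in C([0,1];C^\omega(\mathbb T^d))\cap\bigcap_{\alpha<1}C^\infty([0,1];C^\alpha(\mathbb T^d)),\tag{1.2}$$
*smooth away from finitely many times, such that*
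$$\lim_{\kappa\to0}\|S^\kappa_{0,1}-\Pi\|_{L^2\to L^2}=0.\tag{1.3}$$
*Thus $2\kappa\int_0^1\|\nabla f^\kappa\|^2dt\to\|f_0-\Pi f_0\|^2$, uniformly for $f_0$ in bounded subsets of $L^2$.*

*Moreover, for every nonconstant $f_0\in L^2$, the transport equation has at least two weak solutions in $L^\infty_tL^2_x$ with datum $f_0$. Both are bounded if $f_0$ is bounded.*

**Theorem 2.** *Let $d\ge3$ and let $\omega$ be a non-Osgood modulus. There is a time-independent divergence-free field $U\in C^\omega(\mathbb T^d)$ such that, for all $f_0\in L^2$, $\kappa>0$ and $t\ge0$,*
$$\|f^\kappa(t)-\Pi f_0\|\le e^{\pi/2-t}\,\|f_0-\Pi f_0\|.$$
*In particular, every nonconstant $L^2$ datum exhibits anomalous dissipation on $[0,2]$.*

Theorem 1 gives a dichotomy. For each modulus, either no field with that modulus dissipates anything anomalously, or a single field dissipates all data totally and uniformly. Theorem 2 answers the three-dimensional question of [EL, §3.2], for every non-Osgood modulus.

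Unlike [HR1], we give no rate in (1.3). We also do not address continuous-in-time dissipation or Obukhov–Corrsin regularity, for which see [AV, BSW, CCS].

### Method and credit

Theorem 1 combines two independent constructions.

In Section 3 we build a flow that collapses each vertical segment of a band to a point. Running it, pausing, and running it backwards gives, as $\kappa\to0$, exactly the average over these segments. Eight such operations compose to $\Pi$, in the strong operator topology. The flow modifies the Peano snake of Alberti, Crippa and Mazzucato [ACM] by occasionally discarding cells, in the spirit of Osgood's curves of positive area. Time-reflected cascades appear in [DEIJ, CCS, HT].

In Section 4 we build a flow whose propagators converge in norm to a compact operator. This upgrades strong convergence to norm convergence. We use Pierrehumbert's random sine shears [P], whose averaged power spectrum is well known to obey a closed equation. Phase averaging and the comparison of nearby diffusivities are also used in [LLT]. The idea of starting from infinitely small scales to gain uniformity in the datum is in [HR1].

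Theorem 2 follows from Theorem 1 by treating time as a coordinate, as suggested in [EL], and proving a resolvent estimate.

## 2. Preliminaries

The operators $S^\kappa_{s,t}$ are contractions that preserve constants and means. The adjoint $(S^\kappa_{s,t})^*$ is the propagator of the *reversed* field $-u(s+t-\cdot)$. We use three estimates, which therefore hold for adjoints as well:
$$\|S^\kappa_{s,t}f-S^0_{s,t}f\|^2\le\kappa\int_s^t\|\nabla S^0_{s,r}f\|^2dr\qquad(u\text{ smooth on }[s,t]),\tag{2.1}$$
$$\|S^\kappa_{s,t}-S^{\kappa'}_{s,t}\|\le\frac{|\kappa-\kappa'|}{2\sqrt{\kappa\kappa'}},\tag{2.2}$$
$$\|S^\kappa_{s,t}\phi-\phi\|\le\Big(\int_s^t\|u\|_\infty\,dr+\sqrt{\kappa(t-s)}\Big)\|\nabla\phi\|.\tag{2.3}$$
To prove them, let $g(r)=(S^\kappa_{r,t})^*g$ with $\|g\|=1$, so that $\kappa\int_s^t\|\nabla g(r)\|^2dr\le\frac12$. If $f(r)$ solves (1.1) with diffusivity $\kappa'\ge0$, then
$$\tfrac d{dr}\langle f,g\rangle=(\kappa-\kappa')\langle\nabla f,\nabla g\rangle,\qquad \tfrac d{dr}\langle\phi,g\rangle=\langle u\cdot\nabla\phi,g\rangle+\kappa\langle\nabla\phi,\nabla g\rangle .$$
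Now integrate and apply Cauchy–Schwarz.

Call a divergence-free field on a compact time interval *admissible* if it has the regularity (1.2), is smooth away from finitely many times, and vanishes to infinite order at both endpoints. Admissibility is preserved by concatenation, reversal and isometries of the torus. It is also preserved by the rescaling $u\mapsto Tu(T\,\cdot)$, which only multiplies $\kappa$ by a constant. So the length of the time interval is irrelevant.

Put $h(r)=r/\omega(r)$. It is nondecreasing by concavity, and $\sum_nh(2^{-n})\le2\int_0^1dr/\omega<\infty$. Choose a positive sequence $g_n\uparrow\infty$ such that
$$\tau_n:=g_n\big(h(2^{-n})+n^{-2}\big)\quad\text{satisfies}\quad\sum_{n\ge1}\tau_n=1 .$$
Then $\tau_n\ge g_1n^{-2}$ and $g_n\le n^2$. Let $t_n=\tau_1+\dots+\tau_n$, and call $[t_{n-1},t_n]$ *step $n$*.

**Lemma 2.1.** *Let $v$ be smooth and divergence-free on $[0,1)\times\mathbb T^2$, and zero near each $t_n$, $n\ge0$. Suppose that on step $n$*
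$$\|\partial_t^a\nabla^bv\|_\infty\le C_aK_n\tau_n^{-1-a}\ell_n^{1-b}\qquad(a\ge0,\ b=0,1),$$
*where $\ell_n\le2^{-n}$ and $K_n=o(g_n)$. Then $v$, extended by $v(1)=0$, is admissible.*

*Proof.* Monotonicity of $h$ and $\omega$ gives $\min(r,\ell)\le h(\ell)\omega(r)$. Hence, on step $n$,
$$\|v\|_{C^\omega}\le CK_nh(2^{-n})/\tau_n\le CK_n/g_n\to0.$$
Also $\|\partial_t^av\|_{C^\alpha}\le C_a'K_n\tau_n^{-1-a}2^{-(1-\alpha)n}\to0$ for all $a\ge 0$ and $\alpha<1$. ∎

## 3. Exact averaging

Let $I=[-\frac14,\frac14]$ and $\mathcal B=\mathbb T\times I$. Define an orthogonal projection on $L^2(\mathbb T^2)$ by
$$E_If(x,y)=\begin{cases}2\int_If(x,y')\,dy',&y\in I,\\ f(x,y),&y\notin I.\end{cases}$$

**Proposition 3.1.** *There is an admissible field on $[0,4]$, with $u(4-t)=-u(t)$, whose propagator is self-adjoint and converges strongly to $E_I$ as $\kappa\to0$.*

### 3.1. Bands in a square

Let $Q=[-\frac12,\frac12]^2$ and let $\mathsf R$ be the rotation by $\pi/2$. Let $\theta\in(0,1)$, $e\in\{-1,0,1\}$ and $\lambda\ge1$.

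A *$(\theta,e,\lambda)$-band* is a smooth embedding $\Gamma:[0,2\theta]\times I'\to Q$, where $I'$ is a closed interval containing $I$ in its interior, with the following properties.

* **(a)** $\Gamma(s,y)=(-\frac12+\lambda s,\,y/\lambda)$ for $s$ near $0$, and $\Gamma(s,y)=\mathsf R^e(\frac12+\lambda(s-2\theta),\,y/\lambda)$ for $s$ near $2\theta$. For $0<s<2\theta$, the point $\Gamma(s,y)$ lies in the interior of $Q$.
* **(b)** $\det\nabla\Gamma=1$, and both components of $Q\setminus\Gamma([0,2\theta]\times I)$ have area $(1-\theta)/2$.

We call $e$ the *type*. We use three classical facts.

* **(M)** Suppose two smooth positive densities on a bounded connected open set agree outside a compact subset and have equal mass. Then a compactly supported diffeomorphism pushes one to the other (Moser [M]).
* **(S)** An area-preserving diffeomorphism of $Q$ that is the identity near $\partial Q$ is the time-one map of a smooth divergence-free field with compact support in $(0,1)\times\operatorname{int}Q$. This is Smale's theorem [S] combined with Moser's argument.
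* **(T)** If two embeddings of $[0,2\theta]\times I'$ satisfy (a) with the same parameters, then a compactly supported diffeomorphism of $\operatorname{int}Q$ carries one to the other. Indeed, their core arcs are isotopic relative to the ends by the smooth Schoenflies theorem. One then uses uniqueness of tubular neighbourhoods and isotopy extension [H, Chapters 4 and 8].

**Lemma 3.2.**

1. *$(\theta,e,1)$-bands exist for all $\theta$ and $e$.*
2. *If $\Gamma_0,\Gamma_1$ are $(\theta,e,\lambda)$-bands, there is a smooth divergence-free field, compactly supported in $(0,1)\times\operatorname{int}Q$, whose time-one map $F$ satisfies $F\circ\Gamma_0=\Gamma_1$ on $[0,2\theta]\times I$.*

*Proof.* (1) Join the midpoints of the two relevant sides by a smooth simple arc $c:[0,2\theta]\to Q$. Near its ends, take it straight, perpendicular to $\partial Q$ and of unit speed. Let $\nu$ be its left unit normal and put $G(s,y)=c(s)+w(s)y\,\nu(s)$. If $0<w\le1$ equals $1$ near the ends and is small outside short end intervals, then $G$ is an embedding satisfying (a).

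Choose a smooth positive density $\mu$ on $Q$ that equals $G_*(ds\,dy)$ near $G([0,2\theta]\times I)$, equals $1$ near $\partial Q$, and gives mass $(1-\theta)/2$ to each complementary component. The first two requirements are compatible by (a). They concern arbitrarily thin neighbourhoods, so the third can also be met. The total mass is $1$. By (M), a compactly supported diffeomorphism $F$ pushes $\mu$ to Lebesgue measure. Take $\Gamma=F\circ G$, shrinking $I'$ if necessary.

(2) By (T) there is $F_0$ with $F_0\circ\Gamma_0=\Gamma_1$ on $[0,2\theta]\times I'$. It preserves area near $\partial Q\cup\Gamma_0([0,2\theta]\times I)$, and it maps each complementary component to one of the same area. Applying (M) in each of the two image components makes $F_0$ area-preserving without changing it on the band. Then apply (S). ∎

Fix a $(\theta,e,1)$-band $\Gamma_{\theta,e}$ for each $\theta$ and $e$, with $\Gamma_{1/2,0}(s,y)=(s-\frac12,y)$.

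### 3.2. Paths of cells

For odd $\lambda$, divide $Q$ into $\lambda^2$ equal square cells. A *path of type $e$* is a sequence of distinct cells in which consecutive cells share an edge. It enters $Q$ at the middle of the left side and leaves at the middle of $\mathsf R^e(\text{right side})$. Each cell of a path has its own type, read off after rotating its entrance edge to the left.

**Full paths.** Take $\lambda=5$ and start in the middle cell of the left column. Write $\mathsf u,\mathsf d,\mathsf l,\mathsf r$ for moves up, down, left and right. Read from left to right, the words
$$\mathsf u^2\mathsf r^4\mathsf d\,\mathsf l^3\mathsf d\,\mathsf r^2\mathsf d\,\mathsf l^3\mathsf d\,\mathsf r^4\mathsf u^2,\qquad \mathsf u^2\mathsf r\,\mathsf d^3\mathsf l\,\mathsf d\,\mathsf r^4\mathsf u\,\mathsf l^2\mathsf u^2\mathsf r\,\mathsf d\,\mathsf r\,\mathsf u^2\mathsf l^2$$
are paths of types $0$ and $1$ through all $25$ cells. Reflecting the second gives type $-1$. In all three paths, the second cell has type $0$.

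**Thinned paths.** Take $\lambda=5^i$ with $i\ge2$. Start with a full path and replace each cell by a rotated, scaled full path of that cell's type. Do this $i-1$ times. In the last round, use the straight path $\mathsf r^4$ instead in one cell of type $0$. For each type this gives a path with $25^i-20$ cells, omitting ten cells on each side.

Suppose one of these paths has type $e$ and $m$ cells, and that $\theta'=\lambda^2\theta/m<1$. Let $\sigma_j$ be the orientation-preserving similarity from $Q$ onto the $j$th cell that takes the left side to the entrance edge. Let $e_j$ be the type of that cell. Define the *patchwork*
$$\Gamma(s,y)=\sigma_j\Gamma_{\theta',e_j}\big(\lambda^2(s-s_{j-1}),y\big),\qquad s\in[s_{j-1},s_j],\quad s_j=2\theta j/m .\tag{3.1}$$
By (a) the pieces join smoothly, and the Jacobian is $1$. Each used cell contributes equal areas to the two sides of the patchwork, and the omitted cells are split equally between the sides. Hence the patchwork is a $(\theta,e,\lambda)$-band.

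### 3.3. The flow

We construct a field $v$, with flow $X_t$, one step at a time. At time $t_n$ there will be a grid of mesh $\ell_n$ on $\mathbb T^2$, a closed path $q_1,\dots,q_{M_n}$ of distinct closed *active* cells, and a number $\theta_n\in(0,1)$. They will satisfy $M_n\ell_n^2\theta_n=\frac12$ and
$$X_{t_n}(x,y)=\sigma_j\Gamma_{\theta_n,e_j}\big(\ell_n^{-2}(x-x_{j-1}),y\big)\quad\text{on }[x_{j-1},x_j]\times I .\tag{3.2}$$
Here $x_j=-\frac12+j/M_n$, and $\sigma_j,e_j$ are the similarity and type of $q_j$. For $n=0$ this holds with $\ell_0=M_0=1$ and $\theta_0=\frac12$.

Each step uses either the three full paths or three thinned paths with the same $\lambda$. It has two parts, which we describe in coordinates where the current cells have unit size.

*First part.* At each edge crossed by the active path, take coordinates $(\xi,\eta)$ centred at its midpoint, with the edge contained in $\{\xi=0\}$. Let $\chi$ be a fixed cutoff supported in $\{|\xi|<\frac1{10},\,|\eta|<\frac13\}$ and equal to $1$ near $\{0\}\times I$. Apply the time-one flow of
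$$(\log\lambda)\,(\partial_\eta,-\partial_\xi)(\xi\eta\chi),$$
reparametrized to have compact support in time. These fields have disjoint supports and are tangent to the edges. Near $\{0\}\times I$ the resulting map is $(\xi,\eta)\mapsto(\lambda\xi,\eta/\lambda)$. So in each active cell, $\Gamma_{\theta,e}$ becomes a $(\theta,e,\lambda)$-band.

*Second part.* In each active cell, use Lemma 3.2(2) to move this band to the patchwork (3.1).

The cells of the inserted paths are the new active cells. Then (3.2) holds at the next level, with mesh $\ell/\lambda$ and with $\theta'$ in place of $\theta$. Let $\Omega_n$ be the union of the active cells at time $t_n$. By construction,
$$\text{after time }t_n\text{, every cell of mesh }\ell_n\text{ is invariant, and }v=0\text{ outside }\Omega_n.\tag{3.3}$$

**The schedule.** Put $\vartheta_0=\frac12$ and
$$\vartheta_{k+1}=\frac{\vartheta_k}{1-20\cdot25^{-i_k}},$$
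where $i_k\ge2$ is the least integer for which $\vartheta_{k+1}<1$. Then $\vartheta_k\uparrow1$. Otherwise $i_k$ would be bounded and $\vartheta_k$ would grow geometrically.

*Phase $k$* consists of some number of full steps at $\theta=\vartheta_k$, followed by one thinned step with $\lambda=5^{i_k}$. Let $k(n)$ be the phase of step $n$. Whatever the lengths of the phases,
$$\theta_n\to1,\qquad|\Omega_n|=\frac1{2\theta_n}\to\frac12=|\mathcal B| .\tag{3.4}$$

Phase $k$ uses rescaled copies of finitely many smooth fields and bands. So there are constants $1\le\Lambda_0\le\Lambda_1\le\cdots$, *independent of the lengths of the phases*, such that $K_n:=\Lambda_{k(n)}$ satisfies the following on step $n$:
$$\begin{gathered}5\le\ell_{n-1}/\ell_n\le K_n,\qquad \|(\nabla X_t)^{-1}\|_{L^\infty(\mathcal B)}\le K_n/\ell_n,\\ \|\partial_t^a\nabla^bv\|_\infty\le K_n\tau_n^{-1-a}\ell_n^{1-b}\qquad(a\le k(n),\ b\le1).\end{gathered}\tag{3.5}$$
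The bound on $(\nabla X_t)^{-1}$ follows from (3.2) at time $t_{n-1}$ and the bounded distortion of a single step.

Let $\eta_n=\sum_{j\le n}25^{j-n}\tau_j$, which tends to $0$. We choose the phases so long that
$$K_n=o(g_n),\qquad K_{2n}^4\,\eta_n\to0.$$
By Lemma 2.1, $v$ is admissible. Define
$$\delta_n=\sum_{j>n}K_j\ell_j,\qquad G_n=\sum_{j\le n}\tau_jK_j^2\ell_j^{-2}.$$
By (3.5), $\delta_n\ge\ell_n$ and $\delta_n\ge\int_{t_n}^1\|v\|_\infty\,dt$. Since $K_j=O(j^2)$, we have $\delta_n\to0$. Splitting the sum at $j=2n$ gives $\delta_{n-1}\le CK_{2n}\ell_n$. Also $G_n\le K_n^2\ell_n^{-2}\eta_n$. Therefore
$$\delta_{n-1}^2G_n\to0.\tag{3.6}$$

### 3.4. Proof of Proposition 3.1

Let $u=v$ on $[0,1]$, $u=0$ on $[1,3]$, and $u(t)=-v(4-t)$ on $[3,4]$. The propagator is $F_\kappa^*F_\kappa$, where $F_\kappa=e^{\kappa\Delta}S^\kappa_{0,1}$. Since $\|F_\kappa\|\le1$,
$$\|F_\kappa^*F_\kappa f-f\|^2\le\|f\|^2-\|F_\kappa f\|^2.$$
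It therefore suffices to show that $\|F_\kappa f\|\to0$ on $\ker E_I$ and that $\|F_\kappa f\|\to\|f\|$ on $\operatorname{ran}E_I$.

**The kernel.** By density, we may assume that $f$ is smooth, is supported in $\mathcal B$, and satisfies $\int f(x,y)\,dy=0$ for all $x$. By (3.2), $f_n=f\circ X_{t_n}^{-1}$ has mean zero on every cell of mesh $\ell_n$.

Let $\|g\|=1$ and $\phi=e^{\kappa\Delta}g$, so that $\|\nabla\phi\|\le\kappa^{-1/2}$. Using (2.1) with (3.5), then (2.3), and then the Poincaré inequality on cells, we get
$$\begin{aligned}|\langle F_\kappa f,g\rangle|&\le\|S^\kappa_{0,t_n}f-f_n\|+\|f\|\,\|(S^\kappa_{t_n,1})^*\phi-\phi\|+|\langle f_n,\phi\rangle|\\&\le C_f\Big(\sqrt{\kappa G_n}+\sqrt{1-t_n}+\delta_n/\sqrt\kappa\Big).\end{aligned}$$
Fix $\varepsilon>0$ and let $n$ be the least index with $\delta_n\le\varepsilon\sqrt\kappa$. As $\kappa\to0$ we have $n\to\infty$, and $\kappa G_n\le\varepsilon^{-2}\delta_{n-1}^2G_n\to0$ by (3.6). So $\limsup_{\kappa\to0}\|F_\kappa f\|\le C_f\varepsilon$ for every $\varepsilon>0$.

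**The range.** The maps $X_{t_n}$ converge uniformly to a continuous measure-preserving map $X$. For smooth $g$, (2.1) and (2.3) give
$$\limsup_{\kappa\to0}\|F_\kappa^*g-g\circ X_{t_n}\|\le\delta_n\|\nabla g\|.$$
Hence $F_\kappa^*g\to g\circ X$ for all $g\in L^2$. If $f=g\circ X$, then $\|f\|=\|g\|$ and $\langle F_\kappa f,g\rangle\to\|f\|^2$, so $\|F_\kappa f\|\to\|f\|$. It remains to show that the closed subspace $\mathcal H=\{g\circ X:g\in L^2\}$ contains $\operatorname{ran}E_I$.

Let $Z$ be a union of cells of mesh $\ell_n$, or a Borel subset of $\mathbb T^2\setminus\Omega_n$. By (3.3), $X_{t_n}^{-1}Z\subset X^{-1}Z$. These two sets have equal measure, so the indicator of $X_{t_n}^{-1}Z$ belongs to $\mathcal H$. We use this twice.

* Let $J$ be one of the intervals $[x_{j-1},x_j]$ at some level. At each later level $n$, let $Z$ be the union of the active cells corresponding to subintervals of $J$. Then $X_{t_n}^{-1}Z$ contains $J\times I$ and has measure $|J\times I|/\theta_n$. By (3.4), $1_{J\times I}\in\mathcal H$.
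* Let $Y\subset\mathbb T^2\setminus\mathcal B$ be Borel, and take $Z=X_{t_n}(Y)\setminus\Omega_n$. Since $X_{t_n}(\mathcal B)\subset\Omega_n$, the set $X_{t_n}^{-1}Z$ differs from $Y$ by measure at most $|\Omega_n|-\frac12$. By (3.4), $1_Y\in\mathcal H$.

These indicators span a dense subspace of $\operatorname{ran}E_I$. ∎

**Corollary 3.3.** *There is an admissible field on $\mathbb T^2$ whose propagator $D^\kappa$ satisfies $D^\kappa\to\Pi$ and $(D^\kappa)^*\to\Pi$ strongly.*

*Proof.* The product $E_{I+3/4}E_{I+1/4}E_{I+1/2}E_I$ is the average over $y\in\mathbb T$. Concatenate the four corresponding translates of the field in Proposition 3.1, followed by the same four fields with $x$ and $y$ exchanged. Strong limits of contractions can be multiplied, and each factor is self-adjoint. ∎

## 4. A flow with a compact limiting propagator

**Proposition 4.1.** *There is an admissible field on $\mathbb T^2$ whose propagator $V^\kappa$ converges in operator norm to a compact operator as $\kappa\to0$.*

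Constants play no role, so in this section all operators act on mean-zero functions. Write $e_k=e^{2\pi ik\cdot x}$ and $|k|=\max(|k_1|,|k_2|)$. Let $P_r$ be the Fourier projection onto $|k|\le r$, and let $P_r^\perp=1-P_r$.

Let $\psi_1\in C_c^\infty(\frac13,\frac23)$ and $\psi_2\in C_c^\infty(\frac23,1)$ be nonnegative with integral $1$. Put $N_n=2^n$, and let $\alpha_n,\beta_n$ be independent uniform phases in $[0,2\pi)$. On step $n$, with $s=(t-t_{n-1})/\tau_n$, define
$$w(t,x)=\frac A{2\pi N_n\tau_n}\Big(\psi_1(s)\sin(2\pi N_nx_2+\alpha_n),\ \psi_2(s)\sin(2\pi N_nx_1+\beta_n)\Big).$$
The absolute constant $A\ge1$ is fixed in Lemma 4.2, and constants after that lemma may depend on it. By Lemma 2.1, every realization of $w$ is admissible.

Let $T_n^\kappa$ be the propagator over step $n$, and let $S_n^\kappa$ be the propagator from $t_n$ to $1$. Primes on operators refer to an independent copy $w'$. We show that, almost surely,
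$$V^\kappa=S_0^\kappa\,(S_0'^\kappa)^*$$
has the required property. This is the propagator of the reversal of $w'$ followed by $w$.

### 4.1. The averaged spectrum

Let $H$ be the propagator over the first two thirds of a step with frequency $N$ and phase $\alpha$. The Feynman–Kac formula gives
$$He_k(x)=e_k(x)\,\mathbb E_W\Big[e^{i\varphi_k}\exp\Big(-i\frac{\rho Ak_1}N\sin(2\pi Nx_2+\alpha+\varphi)\Big)\Big].$$
Here $W$ is a planar Brownian motion, $\varphi_k$ is a real random variable that does not depend on $x$ or $\alpha$, and
$$\rho e^{i\varphi}=\int\tilde\psi(s)\,e^{2\pi iN\sqrt{2\kappa}\,W^{(2)}_s}\,ds,\qquad 0\le\rho\le1,$$
for a probability density $\tilde\psi$ supported in $[0,1]$.

Expanding $e^{iz\sin\phi}=\sum_mJ_m(z)e^{im\phi}$ in Bessel functions, we obtain
$$He_k=\sum_mc_m(k)e^{im\alpha}e_{k+(0,mN)},\qquad|c_m(k)|^2\le\mathbb E_W\,J_m(\rho Ak_1/N)^2,$$
where $c_m(k)$ does not depend on $\alpha$. If $f$ is independent of $\alpha$, averaging $|\widehat{Hf}|^2$ over $\alpha$ removes all cross terms. The vertical shear is treated in the same way.

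Consequently, the expected spectrum $\mathbb E|\hat f(k)|^2$ is dominated, step by step, by its evolution under the following Markov transition $k\to k'$ on $\mathbb Z^2\setminus\{0\}$:
$$\begin{aligned}k_2'&=k_2+mN&&\text{with probability }J_m(\rho Ak_1/N)^2,\\ k_1'&=k_1+m'N&&\text{with probability }J_{m'}(\rho'Ak_2'/N)^2.\end{aligned}\tag{4.1}$$
The factors $\rho,\rho'$ are sampled independently at each step, with laws that do not depend on $k$. Inserting a Fourier projection between steps kills the chain outside the corresponding set.

If $\kappa=0$, then $\rho=\rho'=1$. In general, $\rho\ge\frac12$ whenever $\sup_{s\le1}|W_s^{(2)}|\le(6N\sqrt{2\kappa})^{-1}$. So for $\kappa\le16^{-b}$, all factors in the first $b$ steps are at least $\frac12$, except with probability at most
$$\varepsilon_b=8b\exp(-4^b/144).$$

**Lemma 4.2.** *Let $\gamma=2^{-10}$. If $A$ is large enough, then for all $k\ne0$, $\rho,\rho'\in[\frac12,1]$ and $r\ge AN$,*
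$$\mathbb P(|k'|\le r)\le\gamma\,(r/|k|)^{1/4},\qquad\mathbb E\big[|k'|^{-1/4};\,|k'|>AN\big]\le\gamma\,|k|^{-1/4}.$$

*Proof.* The law $(J_m(z)^2)_{m\in\mathbb Z}$ has characteristic function $J_0(2z\sin(t/2))$, and $|J_0(s)|\le|s|^{-1/2}$. Esseen's inequality bounds the probability of an interval of length $L$ by $CL$ times the integral over $[0,1/L]$ of the modulus of the characteristic function. Hence
$$\sum_{m\in\mathcal I}J_m(z)^2\le C(L/|z|)^{1/2}\quad\text{for every interval }\mathcal I\text{ of length }L\ge1.\tag{4.2}$$
We also use the standard bound $|J_m(z)|\le(|z|/2)^{|m|}/|m|!$, which is at most $2^{-|m|}$ when $|m|\ge4|z|$.

We claim that, with $C$ independent of $A$,
$$\mathbb P(|k_2'|\le s)\le C(s/|k|)^{1/2}\qquad(s\ge N).\tag{4.3}$$
If $|k_1|\ge|k|/(8A)$, this follows from (4.2). Otherwise $|k_2|=|k|$, and $z=\rho Ak_1/N$ satisfies $|z|\le|k|/(8N)$. We may assume $s\le|k|/2$. The event then forces $|m|\ge|k|/(2N)\ge4|z|$. Its probability is at most $C4^{-|k|/(2N)}\le C(N/|k|)^{1/2}$, which proves (4.3).

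Now take $s=rA^{-1/2}\ge N$. Given $|k_2'|>s$, (4.2) bounds the probability of $|k_1'|\le r$ by $C(r/(As))^{1/2}=CA^{-1/4}$. Thus
$$\mathbb P(|k'|\le r)\le\mathbb P(|k_2'|\le s)+CA^{-1/4}\,\mathbb P(|k_2'|\le r)\le\epsilon\,(r/|k|)^{1/2},$$
where $\epsilon=C'A^{-1/4}$. A probability is at most its square root, so the first assertion holds with constant $\sqrt\epsilon$. The expectation in the second assertion is at most
$$\frac14\int_0^\infty r^{-5/4}\min\big(1,\epsilon(r/|k|)^{1/2}\big)\,dr=2\sqrt\epsilon\,|k|^{-1/4}.$$
Choose $A$ so that $2\sqrt\epsilon\le\gamma$. ∎

### 4.2. Decomposition by the first visit to low frequencies

For $0\le n<b$, put $r_b=A8^b$ and
$$L^\kappa_{n,b}=T_b^\kappa P^\perp_{AN_{b-1}}T_{b-1}^\kappa\cdots P^\perp_{AN_{n+1}}T_{n+1}^\kappa,\qquad B^\kappa_{n,b}=P_{r_b}L^\kappa_{n,b}.$$
Iterating Lemma 4.2 gives, for deterministic $f$, $r\ge AN_b$ and $0\le\kappa\le16^{-b}$,
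$$\mathbb E\|P_rL^\kappa_{n,b}f\|^2\le\gamma^{b-n}\sum_k(r/|k|)^{1/4}|\hat f(k)|^2+1_{\kappa>0}\,\varepsilon_b\|f\|^2.\tag{4.4}$$
In particular,
$$\mathbb E\|B^\kappa_{n,b}f\|^2\le C_n2^{-9b}\|f\|^2.\tag{4.5}$$

Let $n_\kappa=\max\{b:\kappa\le16^{-b}\}$. Insert $1=P_{AN_b}+P^\perp_{AN_b}$ successively after steps $n+1,\dots,n_\kappa-1$. This gives
$$S_n^\kappa=\sum_{b=n+1}^{n_\kappa}Y_b^\kappa B^\kappa_{n,b}+S^\kappa_{n_\kappa}P^\perp_{r_{n_\kappa}}L^\kappa_{n,n_\kappa},\tag{4.6}$$
where the contractions $Y_b^\kappa$ are defined by $Y_b^\kappa=S_b^\kappa P_{AN_b}$ for $b<n_\kappa$, and $Y^\kappa_{n_\kappa}=S^\kappa_{n_\kappa}$.

The first third of step $n_\kappa+1$ is pure diffusion. So the last term in (4.6) has norm at most
$$\exp(-\kappa r_{n_\kappa}^2\tau_{n_\kappa+1})\le\exp(-c\,4^{n_\kappa}n_\kappa^{-2}),$$
which tends to $0$ as $\kappa\to0$.

**Lemma 4.3.** *Almost surely, for all integers $n\ge0$ and $R\ge1$,*
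$$\sum_{b>n}\ \sup_{\kappa\le16^{-b}}\|B^\kappa_{n,b}P_R\|<\infty,\qquad\sum_{a,b\ge1}\ \sup_{\kappa\le16^{-\max(a,b)}}\|B^\kappa_{0,b}(B'^\kappa_{0,a})^*\|<\infty .$$
*Each operator in these sums converges in norm, as $\kappa\to0$, to its value at $\kappa=0$.*

*Proof.* Let $G^\kappa$ be one of these operators. Put $m=b$ in the first case and $m=\max(a,b)$ in the second. Constants may depend on $n$ and $R$. We first show that
$$\mathbb E\|G^\kappa\|^2\le C8^{-m}\qquad\text{for each }\kappa\in[0,16^{-m}].\tag{4.7}$$
Bound the operator norm by the Hilbert–Schmidt norm. In the first case, (4.7) follows directly from (4.5). In the second case, by taking adjoints we may assume $a\le b$. Then $(B'^\kappa_{0,a})^*$ is a contraction, is independent of $B^\kappa_{0,b}$, and annihilates all but $C2^{6a}$ of the $e_k$. So (4.5) gives the bound $C2^{6a-9b}\le C8^{-m}$.

The operator $G^\kappa$ is a product of Fourier projections and at most $2m$ step propagators or their adjoints. By (2.2),
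$$\|G^\kappa-G^{\kappa'}\|\le Cm\,|\log(\kappa/\kappa')|.$$
Its rightmost factor projects onto frequencies at most $C8^m$. During an inviscid step, the $\dot H^1$ norm grows by at most a factor $(1+A)^2$. Telescoping and (2.1) therefore give
$$\|G^\kappa-G^0\|\le C_1^m\sqrt\kappa$$
for some $C_1\ge2$. This proves the last assertion of the lemma.

Take a net of $[(2C_1)^{-2m},16^{-m}]$ with spacing $2^{-m}$ in $\log\kappa$, and add the point $0$. The net has at most $Cm2^m$ points. Every $G^\kappa$ with $\kappa\le16^{-m}$ is within $Cm2^{-m}$ of its value at a net point. By (4.7),
$$\mathbb E\sup_{\kappa\le16^{-m}}\|G^\kappa\|\le Cm2^{-m}+(Cm2^m8^{-m})^{1/2}\le Cm2^{-m}.$$
Hence both sums have finite expectation. ∎

### 4.3. Strong convergence of one cascade

**Lemma 4.4.** *Let $k^{(n)}$ be the chain (4.1) after step $n$, with $\kappa=0$, and put $x_n=|k^{(n)}|/N_n$. For each $K>1$, almost surely $x_n\in[1/K,K]$ for only finitely many $n$.*

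*Proof.* Let $\mathcal E=\{x_n\to\infty\}$. Condition on the chain up to step $n$.

Suppose first that $x_n>A$. By Lemma 4.2, the probability that the first return to $\{x\le A\}$ occurs at step $n+j$ is at most $(2\gamma)^j$. Also,
$$\mathbb E\big[x_{n+j}^{-1/4};\ \text{no return through step }n+j\big]\le(2\gamma)^j.$$
So with probability at least $\frac12$ the chain never returns, and in that case $x_{n+j}\to\infty$ almost surely.

Next put $\zeta=k^{(n)}/N_{n+1}$. The probability that $x_{n+1}>A$ is
$$\sum_{m,m'}J_m(A\zeta_1)^2\,J_{m'}(A(\zeta_2+m))^2\;1_{|(\zeta_1+m',\,\zeta_2+m)|>A}.$$
This function of $\zeta$ does not depend on $n$ and is lower semicontinuous. It is positive for $\zeta\ne0$, because $J_0(0)=1$ and, for $z\neq0$, $J_m(z)\neq0$ for all large $m$. It is therefore bounded below on compact annuli.

It follows that $\mathbb P(\mathcal E\mid k^{(0)},\dots,k^{(n)})\ge c_K>0$ whenever $x_n\in[1/K,K]$. By Lévy's zero–one law, this happens only finitely often on $\mathcal E^c$, almost surely. On $\mathcal E$ the conclusion is immediate. ∎

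**Lemma 4.5.** *Almost surely, every $S_b^\kappa$, $b\ge0$, converges strongly as $\kappa\to0$.*

*Proof.* We have $S_0^\kappa=S_b^\kappa T_b^\kappa\cdots T_1^\kappa$, and $T_b^\kappa\cdots T_1^\kappa$ converges strongly to a unitary operator. So it suffices to prove almost sure convergence of $S_0^\kappa f$ for each $f=e_k$.

Let $f_n=T_n^0\cdots T_1^0f$. Since $\int_{t_n}^1\|w\|_\infty\,dt\le C/N_n$, the estimates (2.1) and (2.3) show that $f_n$ has a weak limit $f_\infty$, that $S_0^\kappa f\rightharpoonup f_\infty$, and that
$$\|P_R(f_n-f_\infty)\|\le CR/N_n.\tag{4.8}$$

Fix $K>1$ and write $f_n=f_n^{\rm lo}+f_n^{\rm mid}+f_n^{\rm hi}$, where $f_n^{\rm lo}=P_{N_n/K}f_n$ and $f_n^{\rm hi}=P^\perp_{KN_n}f_n$. By (4.8), $\|f_n^{\rm lo}\|\le\|f_\infty\|+C/K$. By Lemma 4.4, $\mathbb E\|f_n^{\rm mid}\|^2\to0$ as $n\to\infty$.

For the high part, (4.6), Lemma 4.3 and dominated convergence give, for every integer $R$,
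$$\limsup_{\kappa\to0}\|S_n^\kappa f_n^{\rm hi}\|\le\|P_R^\perp f_n^{\rm hi}\|+\sum_{b>n}\|P_{AN_b}L^0_{n,b}P_Rf_n^{\rm hi}\|.$$
The function $f_n$ is independent of the phases after step $n$. Take expectations, use (4.4), and let $R\to\infty$:
$$\mathbb E\limsup_{\kappa\to0}\|S_n^\kappa f_n^{\rm hi}\|\le\sum_{j\ge1}\gamma^{j/2}(A2^j/K)^{1/8}\le CK^{-1/8}.$$

For fixed $n$ we have $S_0^\kappa f-S_n^\kappa f_n\to0$ as $\kappa\to0$. Combine the three bounds, let $n\to\infty$, and then let $K\to\infty$. This yields
$$\mathbb E\Big[\limsup_{\kappa\to0}\|S_0^\kappa f\|-\|f_\infty\|\Big]\le0.$$
The integrand is nonnegative by weak convergence, so it vanishes almost surely. Weak convergence together with convergence of norms gives strong convergence. ∎

*Proof of Proposition 4.1.* Fix phases for which Lemma 4.3 holds and Lemma 4.5 holds for both copies. By (4.6),
$$V^\kappa=\sum_{a,b\le n_\kappa}Y_b^\kappa\,B^\kappa_{0,b}(B'^\kappa_{0,a})^*\,(Y'^\kappa_a)^*+o(1)$$
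in operator norm. For fixed $b$ and small $\kappa$, we have $Y_b^\kappa=S_b^\kappa P_{AN_b}$. This converges in norm, by Lemma 4.5 and because $P_{AN_b}$ has finite rank. The same holds for $Y_a'^\kappa$. So each summand converges in norm to a finite-rank operator.

Lemma 4.3 supplies a summable majorant. Hence $V^\kappa$ converges in norm to a norm-convergent sum of finite-rank operators, which is compact. ∎

## 5. Proof of Theorem 1

Let $d=2$. Run the field of Corollary 3.3 and then that of Proposition 4.1. Let $V=\lim V^\kappa$, now on all of $L^2$. Since $V^\kappa\Pi=\Pi$,
$$\|V^\kappa D^\kappa-\Pi\|=\|V^\kappa(D^\kappa-\Pi)\|\le\|V^\kappa-V\|+\|((D^\kappa)^*-\Pi)V^*\|.$$
The last term tends to zero, because $V^*$ is compact and the bounded family $(D^\kappa)^*-\Pi$ tends to zero strongly.

For $d>2$, run this planar field successively in the variables $(x_1,x_j)$, $j=2,\dots,d$. Let $\Pi_{1j}$ denote the average over these two variables. The $j$th propagator is the tensor product of the planar propagator with a heat semigroup in the other variables. It is therefore within $o(1)$, in norm, of $\Pi_{1j}$ times that semigroup. The product of these Fourier multipliers is $\Pi$. This proves (1.3).

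To obtain non-uniqueness, precede the whole field by the field of Corollary 3.3 in each plane $(x_1,x_j)$. This does not affect (1.3). Let $T$ be the end of this initial part. Then $S^\kappa_{0,T}\to\Pi$ strongly.

By (2.3) and weak compactness, vanishing diffusivity produces weakly continuous transport solutions from any datum and any starting time. They are bounded if the datum is bounded. Any such solution starting from $f_0$ at time $0$ equals $\Pi f_0$ at time $T$.

On the other hand, $[0,T]$ is a union of blocks from Proposition 3.1, and on each block the field is odd about the midpoint. On each block in turn, take a solution on the first half and reflect it in time. This gives a solution equal to $f_0$ at time $T$, which we then continue. The two solutions differ if $f_0$ is nonconstant.

Finally, rescale the time interval to $[0,1]$. ∎

## 6. Proof of Theorem 2

Write points of $\mathbb T^d$ as $(x,z)\in\mathbb T^{d-1}\times\mathbb T$. Let $u$ be the admissible field of Theorem 1 on $\mathbb T^{d-1}$, rescaled to the time interval $[0,\frac12]$ and extended by zero to $[\frac12,1]$. Fix a nonzero $\chi\in C_c^\infty(\frac12,1)$ with $0\le\chi\le\frac12$. With $\mathbf e_1$ the first coordinate vector, set
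$$U(x,z)=\Big(u(z,x)-\frac{\chi'(z)}{2\pi}\sin(2\pi x_1)\,\mathbf e_1,\ \ 1+\chi(z)\cos(2\pi x_1)\Big).$$
Then $U\in C^\omega$, $\operatorname{div}U=0$, $\partial_zU\in L^\infty$ and $\frac12\le U_d\le\frac32$.

The operator $\mathcal L_\kappa=U\cdot\nabla-\kappa\Delta$, with domain $H^2$, is m-accretive on mean-zero $L^2$. Wei's theorem [W, Theorem 1.3] states that for such an operator
$$\|e^{-t\mathcal L_\kappa}\|\le e^{\pi/2-t\Psi_\kappa},\qquad\Psi_\kappa=\inf\{\|(\mathcal L_\kappa+i\lambda)f\|:\lambda\in\mathbb R,\ \|f\|=1\}.$$
Replacing $U$ by $MU$ multiplies $\inf_{\kappa>0}\Psi_\kappa$ by $M$. So it suffices to show that this infimum is positive.

Suppose it is zero. Then there are sequences $\kappa$, $\lambda$, $f$, whose index we suppress, with
$$\|f\|=1,\qquad\textstyle\int f=0,\qquad g:=(\mathcal L_\kappa+i\lambda)f\to0 .$$

**Step 1: diffusion in $z$ is negligible.** The real and imaginary parts of $\langle g,f\rangle$ give
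$$\kappa\|\nabla f\|^2\le\|g\|,\qquad|\lambda|\le\|U\|_\infty\|\nabla f\|+\|g\|.$$
Together with the Poincaré inequality, these imply
$$\kappa\to0,\qquad\sqrt\kappa\,\|\nabla f\|\to0,\qquad\sqrt\kappa\,\lambda\to0.\tag{6.1}$$
The real part of $\langle g,-\partial_z^2f\rangle$ gives
$$\kappa\|\partial_z^2f\|^2\le\|\partial_zU\|_\infty\|\nabla f\|^2+\|g\|\,\|\partial_z^2f\|.$$
Multiplying by $\kappa$ shows that $\kappa\|\partial_z^2f\|\to0$. Hence
$$U\cdot\nabla f+i\lambda f-\kappa\Delta_xf=:\tilde g\to0\quad\text{in }L^2.\tag{6.2}$$

Write $f(z)=f(\cdot,z)$. Below, $o(1)$ is understood in $L^2(\mathbb T^{d-1})$, uniformly in $z$. By (6.2),
$$\frac d{dz}\int U_d|f|^2dx=-2\kappa\int|\nabla_xf|^2dx+2\operatorname{Re}\int\tilde g\bar f\,dx .$$
The right side tends to $0$ in $L^1(dz)$. Since $\|f\|=1$, the norms $\|f(z)\|$ are eventually bounded above and away from zero, uniformly in $z$.

**Step 2: the slab $0\le z\le\frac12$.** Here (6.2) is a forced advection–diffusion equation with $z$ as time. By Duhamel's formula,
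$$e^{i\lambda z}f(z)=S^\kappa_{0,z}f(0)+o(1).\tag{6.3}$$
Theorem 1 now gives
$$f(\tfrac12)=c+o(1),\qquad c:=e^{-i\lambda/2}\int f(x,0)\,dx .\tag{6.4}$$
By Step 1, $|c|$ is bounded above and away from zero.

**Step 3: the slab $\frac12\le z\le1$.** Here $U$ is smooth and $U_d\ge\frac12$. Let $\sigma$ be the smooth travel time defined by $U\cdot\nabla\sigma=1$ and $\sigma(x,\frac12)=0$. Put $q=f-ce^{-i\lambda\sigma}$. Then $U\cdot\nabla q+i\lambda q=\kappa\Delta_xf+\tilde g$, so
$$\frac d{dz}\int U_d|q|^2dx=-2\kappa\operatorname{Re}\int\nabla_xf\cdot\nabla_x\bar q\,dx+2\operatorname{Re}\int\tilde g\bar q\,dx .$$
Since $|\nabla_xq|\le|\nabla f|+C|\lambda|$, the right side tends to $0$ in $L^1(dz)$ by (6.1). Also $q(\frac12)=o(1)$ by (6.4). Therefore
$$f(z)=ce^{-i\lambda\sigma(\cdot,z)}+o(1)\qquad(\tfrac12\le z\le1).\tag{6.5}$$

**Step 4: closing the loop.** Let $r(x)=\sigma(x,1)$. Since $f(0)=f(1)$, (6.4) and (6.5) imply
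$$\Big|\int e^{-i\lambda r(x)}dx\Big|\to1.\tag{6.6}$$
The smooth function $r$ is not constant. It equals $\int_{1/2}^1(1+\chi)^{-1}dz$ at $x_1=0$, and $\int_{1/2}^1(1-\chi)^{-1}dz$ at $x_1=\frac12$. So the push-forward of Lebesgue measure under $r$ has a nonzero absolutely continuous part.

The Fourier transform of that part has modulus strictly less than its mass at every $\lambda\ne0$, and it tends to $0$ at infinity. Hence (6.6) forces $\lambda\to0$.

Now (6.5) gives $f(z)=c+o(1)$ for $z\in[\frac12,1]$, and then (6.3) gives the same for $z\in[0,\frac12]$. Since $|c|$ is bounded away from zero, this contradicts $\int f=0$. ∎
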